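\documentclass{article}

\usepackage{latexsym,amsmath,amsfonts,amssymb,times}

\title{Coloring 3-colorable graphs with $n^{1/7}$ colors ---
vector coloring, entropy and quasi-polynomial time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\def\R{{\mathbb R}}
\def\Exp{\mathbb{E}}
\def\law{\mathop{\rm law}\nolimits}
\def\one{{\bf 1}}
\let\eps\varepsilon

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newenvironment{proof}{\par\medskip\noindent{\bf Proof: }}
  {\unskip\hbox{}\hfill$\Box$\par\bigskip}

\begin{document}
\maketitle

\begin{abstract}
We give a randomized quasi-polynomial time algorithm that colors every
3-colorable graph on $n$ vertices with $O(n^{0.1425})=o(n^{1/7})$ colors.
The best previous bound is $O(n^{0.1537})$, attained in polynomial time by
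Deguchi, Kawarabayashi, Yoneda, and Yoneda [arXiv:2610.35859];
to our knowledge, no better exponent was known in quasi-polynomial time.

The only semidefinite program we solve is the one for the vector chromatic number.
If its rounding fails, then every vertex set that retains a noticeable share of
the conflicts must be large. We prove this by an entropy inequality derived from
optimal transport. One such set has only polylogarithmically many large
eigenvalues, and this allows us to find a large, almost monochromatic set in it.
\end{abstract}

\section{Introduction}

Graphs in this paper are finite and simple. For $U\subseteq V(G)$ we write $N(U)$
for the set of vertices with a neighbor in~$U$. Logarithms are natural, and
\emph{quasi-polynomial} means at most $\exp((\log n)^{O(1)})$, where $n=|V(G)|$.

A \emph{vector 3-coloring} of $G$ assigns unit vectors $x_v$ to the vertices so that
$$
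  \langle x_u,x_v\rangle\le-\frac12 \qquad\hbox{for every edge $uv$.}
$$
If one exists, we write $\chi_v(G)\le 3$. Karger, Motwani, and Sudan~\cite{KMS}
introduced this notion to attack the following problem: given a graph that is
promised to be 3-colorable, color it efficiently with as few colors as possible.
\v{S}\'amal~\cite{Samal} showed that the vector chromatic number $\chi_v$ approximates
the cubical chromatic number, $\chi_v\le\chi_q\le\frac\pi2\chi_v$. In this context
he discussed the above problem and the barrier found by Feige, Langberg, and
Schechtman~\cite{FLS}: there are arbitrarily large graphs with $\chi_v(G)\le3$ and no
independent set larger than $n^{0.843}$. So an algorithm that is to use fewer than
$n^{0.157}$ colors needs more than a vector coloring.

The first polynomial-time algorithms used $O(n^{1/2})$ colors (Wigderson~\cite{Wig}),
$n^{3/8+o(1)}$ colors (Blum~\cite{Blum}), and $n^{1/4+o(1)}$ colors~\cite{KMS}.
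A long series of papers \cite{BK,ACC,Chl,KT,KTY,BHL,MM,Anand} lowered the exponent
further. The current record is $O(n^{0.1537})$, due to Deguchi, Kawarabayashi,
Yoneda, and Yoneda~\cite{DKYY}. Our main result is the following.

\begin{theorem}\label{t:main}
There is a randomized quasi-polynomial time algorithm that, given a 3-colorable
graph on $n$ vertices, finds with high probability a proper coloring with
$O(n^{0.1425})$ colors.
\end{theorem}

We stress that the running time is not polynomial, so the polynomial-time record
remains that of~\cite{DKYY}. Extra time was known to help on special instances,
such as graphs with few large eigenvalues~\cite{AG}. Theorem~\ref{t:main} makes no
assumption on the graph.

As in~\cite{Blum}, it is enough to make progress in small steps. Put $\gamma=0.1425$
and call a nonempty independent set $U$ in an $n$-vertex graph \emph{good} if
$|U\cup N(U)|\le n^{\gamma}|U|$. In particular, every independent set of size at
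least $n^{1-\gamma}$ is good.

\begin{observation}\label{o:good}
To prove Theorem~\ref{t:main} it suffices to find a good set in every sufficiently
large 3-colorable graph, in quasi-polynomial time and with probability at least~$1/2$.
\end{observation}

\begin{proof}
We can test whether a set is good, so repetition makes the failure probability
negligible. Find a good set $U$, delete $U\cup N(U)$, and continue until at most
$n/2$ vertices remain. The union of the sets found is independent and has at least
$n^{1-\gamma}/2$ vertices. Give it a new color and start again on all uncolored
vertices. Their number halves after $O(n^\gamma)$ colors, and we sum a geometric series.
\end{proof}

Starting with Blum and Karger~\cite{BK}, coloring algorithms have distinguished two
cases according to the \emph{degree}: semidefinite programming deals with small
degrees and combinatorial arguments with large ones. We use a different measure.
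Suppose that rounding a vector coloring does not produce a good set. We weight each
edge by how often it spoils the rounding, and look at \emph{pieces}: vertex sets in
which the average weighted degree is smaller than in the whole graph by a factor of
at most about $n^{\theta}$, for a tiny $\theta>0$.
In Sections~\ref{sec:basic} and~\ref{sec:round} we prove that \emph{every} piece has
at least $n^{5.03\gamma-o(1)}$ vertices. In Section~\ref{sec:mono} we find
\emph{one} piece in which we can locate an almost monochromatic set of nearly the
same size. An almost monochromatic set well above the size $n^{1-2\gamma}$ yields a
good set. So all we need is $5.03\gamma>1-2\gamma$.

Several ingredients are borrowed. The rounding procedure, and the idea of extracting
geometric information from its failure, are those of Arora, Chlamt\'a\v{c}, and
Charikar~\cite{ACC}, who build on~\cite{KMS}. Passing to a subgraph with few large
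eigenvalues and searching through its eigenspace is the method of Arora, Barak, and
Steurer~\cite{ABS} and Kolla~\cite{Kolla}. We use it in a different range, giving up
all but an $n^{-\theta}$ fraction of the degree in exchange for polylogarithmic
dimension. The threshold $n^{1-2\gamma}$ for monochromatic sets is Blum's~\cite{Blum}.
What is new is the lower bound on the size of pieces (Theorem~\ref{t:entropy} and
Lemma~\ref{l:round}), and its use in place of the degree dichotomy.

\section{Basic inequalities}\label{sec:basic}

In this section we bound from below the entropy of a random vector that can be
correlated with Gaussian noise in a prescribed way. No graphs appear yet.

We write $H$ for Shannon entropy, $I(\cdot\,;\cdot)$ for mutual information,
$D(\cdot\|\cdot)$ for relative entropy, and $\Gamma$ for the standard Gaussian
measure on~$\R^d$. The squared Wasserstein distance $W^2(\mu,\nu)$ is the minimum of
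$\Exp|Y-Y'|^2$ over all couplings of $Y\sim\mu$ and $Y'\sim\nu$. We shall use the identity
\begin{equation}\label{eq:chain}
  \Exp\, D\bigl(\law(Y\mid X)\,\|\,\Gamma\bigr)=I(X;Y)+D\bigl(\law(Y)\,\|\,\Gamma\bigr)\,.
\end{equation}

Throughout the section $u$ is a random element of a finite set $V$, vectors
$Z_a\in\R^d$ ($a\in V$) are fixed, and $\xi\sim\Gamma$ is independent of~$u$.
We put $\tau=\Exp|Z_u|^2$. For $s\ge0$ we let $Y_s=sZ_u+\xi$, $\mu_s=\law(Y_s)$, and
$$
  J(s)=I(u;Y_s),\qquad K(s)=D(\mu_s\|\Gamma),\qquad
  m(s)=\Exp\bigl|Z_u-\Exp[Z_u\mid Y_s]\bigr|^2 .
$$
By Equation~\eqref{eq:chain},
\begin{equation}\label{eq:JK}
  J(s)+K(s)=s^2\tau/2\,.
\end{equation}

We need three known results. The first is due to Guo, Shamai, and Verd\'u~\cite{GSV}
and the second to Talagrand~\cite{Tal}. The third is the evolution variational
inequality for the Ornstein--Uhlenbeck flow, see Theorem~11.1.4 and Section~11.2
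of~\cite{AGS}.

\begin{lemma}\label{l:known}
Let $\nu$ and $\nu_0$ be probability measures on $\R^d$ with finite relative entropy
with respect to~$\Gamma$.
\begin{enumerate}
\item The function $m$ is continuous and nonincreasing, and $J(s)=\int_0^s t\,m(t)\,dt$.
  In particular, $\int_0^\infty t\,m(t)\,dt\le H(u)$.
\item $W^2(\nu,\Gamma)\le 2D(\nu\|\Gamma)$. In particular, the mean of $\nu$ has
  squared length at most $2D(\nu\|\Gamma)$.
\item Let $\nu_r$ be the law of $e^{-r}Y+\sqrt{1-e^{-2r}}\,Y'$, where $Y\sim\nu_0$ and
  $Y'\sim\Gamma$ are independent. Then $r\mapsto W^2(\nu_r,\nu)$ is locally absolutely
  continuous on $(0,\infty)$, and for almost every $r$
  $$
    \frac{d}{dr}W^2(\nu_r,\nu)+W^2(\nu_r,\nu)\le 2D(\nu\|\Gamma)-2D(\nu_r\|\Gamma)\,.
  $$
\end{enumerate}
\end{lemma}

Now let $v$ be another random element of $V$ that has \emph{the same law as $u$} and
depends on $(u,\xi)$ in an arbitrary way. Put
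$$
  b=-\Exp\langle Z_u,Z_v\rangle\,;
$$
by the Cauchy--Schwarz inequality $b\le\tau$. The next lemma limits how well $v$ can
follow the noise. (Information-theoretic integrals are known to describe Gaussian
suprema up to constant factors, see, e.g., Liu~\cite{Liu}. For us both the constant
and the truncation at $\tau-b$ matter.)

\begin{lemma}\label{l:width}
$\displaystyle \Exp\langle\xi,Z_v\rangle\le\int_0^\infty\min\{m(t),\tau-b\}\,dt$.
\end{lemma}

\begin{proof}
Fix $\lambda>0$ and let $\nu=\law(\xi-\lambda Z_u)$. This is the image of $\mu_\lambda$
under $y\mapsto-y$, hence $D(\nu\|\Gamma)=K(\lambda)$. Put $\Phi(t)=W^2(\mu_t,\nu)$.
The flow in part~3 of Lemma~\ref{l:known} takes $\mu_s$ to $\mu_{se^{-r}}$. So for
almost every $t>0$ we have $-t\Phi'(t)+\Phi(t)\le2K(\lambda)-2K(t)$. By
Equation~\eqref{eq:JK} this reads
$$
  \Bigl(\frac{\Phi(t)}t\Bigr)'\ge
  \tau\Bigl(1-\frac{\lambda^2}{t^2}\Bigr)-2\,\frac{J(t)-J(\lambda)}{t^2}\,.
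$$
Part~1 and Fubini's theorem give
$\int_\lambda^\infty (J(t)-J(\lambda))\,t^{-2}\,dt=\int_\lambda^\infty m(t)\,dt$.
Thus, integrating from $\lambda$ to $s>\lambda$ and using $\Phi(\lambda)\ge0$, we get
$$
  \frac{\Phi(s)}s\ge \tau(s-2\lambda)-2\int_\lambda^\infty m(t)\,dt\,.
$$

On the other hand, let $\xi'\sim\Gamma$ be independent of everything else. Then
$sZ_v+\xi'$ has law $\mu_s$, so as $s\to\infty$,
$$
  \Phi(s)\le\Exp\bigl|sZ_v+\xi'-(\xi-\lambda Z_u)\bigr|^2
  =s^2\tau-2s\bigl(\Exp\langle\xi,Z_v\rangle+\lambda b\bigr)+O(1)\,.
$$
Comparing the two estimates and letting $s\to\infty$ we obtain
$$
  \Exp\langle\xi,Z_v\rangle\le\lambda(\tau-b)+\int_\lambda^\infty m(t)\,dt\,.
$$
As $m$ is nonincreasing, the infimum of the right-hand side over $\lambda>0$ is the
integral in the statement.
\end{proof}

Lemma~\ref{l:width} says nothing about the part of $m$ above the level $\tau-b$.
We can bound this part as well, provided that
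\begin{equation}\label{eq:fixed}
  \Exp\bigl[\xi-\tfrac12Z_u \bigm| v\bigr]=Z_v\,.
\end{equation}

\begin{lemma}\label{l:growth}
If Equation~\eqref{eq:fixed} holds, then
$2J(s)\ge\frac34e^{1/4}(1-e^{-s^2})\,\tau$ for every $s\ge\frac12$.
\end{lemma}

\begin{proof}
Put $\zeta=\xi-\frac12Z_u$; as before, $D(\law(\zeta)\|\Gamma)=K(\frac12)$.
For $t\ge0$ let $Y=tZ_v+\xi'$, with $\xi'\sim\Gamma$ independent of everything else.
The variables $\zeta$ and $Y$ are independent given~$v$. Therefore
$I(\zeta;Y)\le I(v;Y)=J(t)$, and Equation~\eqref{eq:fixed} implies
$\Exp[\zeta\mid Y]=\Exp[Z_v\mid Y]$. By part~2 of Lemma~\ref{l:known} and
Equation~\eqref{eq:chain},
$$
  \tau-m(t)=\Exp\bigl|\Exp[\zeta\mid Y]\bigr|^2
  \le2\,\Exp\,D\bigl(\law(\zeta\mid Y)\,\|\,\Gamma\bigr)\le2J(t)+2K(\tfrac12)\,.
$$
In other words, $m(t)\ge f(t)$ for $f(t)=\tau-2J(t)-2K(\frac12)$. Hence
$f'(t)=-2t\,m(t)\le-2tf(t)$, and $e^{t^2}f(t)$ is nonincreasing.
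Equation~\eqref{eq:JK} gives $f(\frac12)=\frac34\tau$. It follows that
$f(0)\ge\frac34e^{1/4}\tau$ and $f(s)\le\frac34e^{1/4-s^2}\tau$.
Finally, $2J(s)=f(0)-f(s)$.
\end{proof}

\begin{corollary}\label{c:linear}
If Equation~\eqref{eq:fixed} holds, then
$2H(u)\ge\frac{11}{20}\tau+\frac{17}{12}b$.
\end{corollary}

\begin{proof}
Put $m_1=\min\{m,\tau-b\}$. The scalar product of Equation~\eqref{eq:fixed} with
$Z_v$ gives $\Exp\langle\xi,Z_v\rangle=\tau-b/2$. So by Lemma~\ref{l:width},
\begin{align*}
  2\int_0^\infty t\,m_1(t)\,dt
  &\ge3\int_0^\infty m_1(t)\,dt-\int_0^{3/2}(3-2t)(\tau-b)\,dt\\
  &\ge3\Bigl(\tau-\frac b2\Bigr)-\frac94(\tau-b)\,.
\end{align*}
Next we use Lemma~\ref{l:growth} with $s^2=2/3$. As
$\frac34e^{1/4}(1-e^{-2/3})=0.4685\ldots>\frac7{15}$, we get
$$
  2\int_0^\infty t\,\bigl(m(t)-m_1(t)\bigr)\,dt\ge2J(s)-s^2(\tau-b)
  \ge\frac7{15}\tau-\frac23(\tau-b)\,.
$$
We add the two inequalities and apply part~1 of Lemma~\ref{l:known}.
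\end{proof}

\section{Semidefinite rounding}\label{sec:round}

In this section we study what happens when the rounding of a vector coloring fails.
The rounding picks a Gaussian vector $g$, keeps the vertices with
$\langle g,x_v\rangle\ge h$, and deletes a maximal matching among them. If the
matching is usually large, then a random edge $uv$ of it has a peculiar property:
seen from $u$, the vector $g$ looks like a Gaussian centered at $hx_u$, and seen from
$v$ it looks like one centered at $hx_v$. We show that this requires many vertices.
Let $\Gamma_y$ denote the measure $\Gamma$ translated by~$y$.

\begin{theorem}\label{t:entropy}
There is an absolute constant $\eps>0$ with the following property. Let $h>0$, and
let $x_a$ $(a\in V)$ be finitely many unit vectors in~$\R^d$. Let $(u,v,g)$ be a
random element of $V\times V\times\R^d$ with the same law as $(v,u,g)$. Suppose that
$$
  \Exp\langle x_u,x_v\rangle\le-\frac12+\eps\qquad\hbox{and}\qquad
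  \Exp\,D\bigl(\law(g\mid u)\,\|\,\Gamma_{hx_u}\bigr)\le\eps h^2\,.
$$
Then $H(u)\ge5.03\,h^2/2$.
\end{theorem}

\begin{proof}
We may assume that $u$ takes every value in $V$ with positive probability. For
functions $f,f':V\to\R^d$ put $(f,f')=\Exp\langle f_u,f'_u\rangle$ and
$\|f\|^2=(f,f)$. Define an operator $P$ by $(Pf)_a=\Exp[f_u\mid v=a]$. By the
symmetry of $(u,v)$, it is self-adjoint with eigenvalues in $[-1,1]$.

We apply part~2 of Lemma~\ref{l:known} to $g-hx_u$, separately for each value of~$u$.
On an extended probability space this gives $\xi\sim\Gamma$, independent of $u$,
such that
$$
  g=hx_u+\xi+\Delta\,,\qquad\Exp|\Delta|^2\le2\eps h^2\,.
$$
Put $e_a=\Exp[\Delta\mid u=a]$ and $e'_a=\Exp[\Delta\mid v=a]$; both functions have
norm at most $\sqrt{2\eps}\,h$. By symmetry,
$\Exp[g\mid v=a]=\Exp[g\mid u=a]=hx_a+e_a$. Consequently
$$
  \Exp[\xi\mid v]=y_v\,,\qquad\hbox{where } y=h(1-P)x+e-e'\,.
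$$
Now define $Z=(1+P/2)^{-1}y$. Then $y-PZ/2=Z$, which is exactly
Equation~\eqref{eq:fixed}. So Corollary~\ref{c:linear} gives $2H(u)\ge Q(Z)$, where
$$
  Q(f)=\frac{11}{20}\|f\|^2-\frac{17}{12}(f,Pf)\,.
$$

Let $Z^0=h(1+P/2)^{-1}(1-P)x$. We have $\|Z^0\|\le4h$ and
$\|Z-Z^0\|\le4\sqrt{2\eps}\,h$, thus $Q(Z)\ge Q(Z^0)-O(\sqrt\eps)\,h^2$ with an
absolute implied constant. Let $\rho_i$ be the distinct eigenvalues of $-P$, and let
$\sigma_i$ be the squared norm of the projection of $x$ to the corresponding
eigenspace. Then $\sum\sigma_i=1$, $\sum\sigma_i\rho_i\ge\frac12-\eps$, and
$$
  Q(Z^0)=h^2\sum_i\sigma_i\psi(\rho_i)\,,\qquad
  \psi(\rho)=\Bigl(\frac{1+\rho}{1-\rho/2}\Bigr)^2
             \Bigl(\frac{11}{20}+\frac{17}{12}\rho\Bigr)\,.
$$

We have $\psi(\frac12)=\frac{151}{30}$ and $19<\psi'(\frac12)<20$. We claim that on
$[-1,1]$ the function $\psi$ lies above its tangent at~$\frac12$. On $[0,1]$ it is
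convex, being a product of positive increasing convex functions. On $[-1,0]$ we have
$\psi\ge-1$, while the tangent is below $-4$. This proves the claim, and so
$Q(Z^0)\ge(\frac{151}{30}-20\eps)h^2$. Since $\frac{151}{30}>5.03$, it remains to
choose $\eps$ small enough.
\end{proof}

From now on $\eps$ is the constant from Theorem~\ref{t:entropy}. By a
\emph{weighting} of an $n$-vertex graph $G=(V,E)$ we mean a symmetric nonnegative
$V\times V$ matrix $B$ that vanishes outside~$E$, has all row sums at most~$1$, and
has total sum at least $n/3$. We put $B(S)=\sum_{a,a'\in S}B(a,a')$, and we call a
nonempty set $S\subseteq V$ a \emph{$\theta$-piece} if
$$
  B(S)\ge\tfrac13\,n^{-\theta}\,|S|\,.
$$
In the next lemma $\gamma$ is not restricted to the value $0.1425$.

\begin{lemma}\label{l:round}
Fix $\gamma\in(0,1)$ and $0<\theta\le\eps\gamma$. There is a randomized
polynomial-time algorithm that, given a sufficiently large graph with $\chi_v(G)\le3$,
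finds with probability at least $1/2$ one of the following:
\begin{enumerate}
\item an independent set of size at least $n^{1-\gamma}$;
\item a weighting in which every $\theta$-piece has at least $n^{5.03\gamma-o(1)}$ vertices.
\end{enumerate}
\end{lemma}

\begin{proof}
By semidefinite programming \cite[Lemma~3.2]{KMS} we find unit vectors $x_a$ with
$\langle x_a,x_{a'}\rangle\le-\frac12+\eps$ for every edge~$aa'$. (As is usual, we
describe the rounding in real arithmetic; polynomially many bits suffice.)
Let $p=4n^{-\gamma}$ and choose $h$ so that a standard normal variable exceeds $h$
with probability~$p$. The standard tail estimates give
$$
  h^2/2=(\gamma+o(1))\log n\,,\qquad e^{-h^2/2}/p=O(h)\,.
$$
For $g\sim\Gamma$ let $V_g=\{a:\langle g,x_a\rangle\ge h\}$. Let $M_g$ be a maximal
matching in $G[V_g]$, chosen by a fixed rule, and let $U_g$ be the set of unmatched
vertices of~$V_g$. Clearly $U_g$ is independent. Put
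$$
  A(a,a')=\Pr[aa'\in M_g]/p\,.
$$
This matrix is symmetric and its row sums are at most~$1$.

We sample $n^{10}$ independent vectors $g$, and we stop if some $U_g$ has at least
$n^{1-\gamma}$ vertices. If $\Exp|U_g|\ge np/2=2n^{1-\gamma}$, then each sample
succeeds with probability at least $n^{-\gamma}$, and we are done. So we may assume
$\Exp|U_g|<np/2$; as $\Exp|V_g|=np$, the entries of $A$ sum to at least $n/2$.
Let $\hat A$ be the empirical estimate of $A$ from our samples. We output
$B=\max\{\hat A-n^{-2},0\}$, taken entrywise. By Hoeffding's inequality, with
probability $1-o(1)$ we have $A-2n^{-2}\le B\le A$ in every entry. In this case $B$
is a weighting, and we show that it has the required property.

Let $S$ be any $\theta$-piece. Choose $(u,v)\in S\times S$ with probability
$B(u,v)/B(S)$, and then choose $g$ from $\Gamma$ conditioned on $uv\in M_g$.
The law of $(u,v,g)$ is symmetric in $u$ and $v$, and $uv$ is always an edge.
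Let $\varphi$ be the density of~$\Gamma$. The density of $(u,g)$ at a point $(a,y)$ is
$$
  \sum_{a'\in S:\,B(a,a')>0}\frac{B(a,a')}{B(S)}\cdot
       \frac{\one[aa'\in M_y]\,\varphi(y)}{p\,A(a,a')}
  \le\frac{\one[a\in V_y]\,\varphi(y)}{p\,B(S)}
  \le\frac{e^{-h^2/2}\,\varphi(y-hx_a)}{p\,B(S)}\,.
$$
The first inequality holds as $B\le A$ and $M_y$ is a matching, the second one as
$\langle y,x_a\rangle\ge h$ for $a\in V_y$. So this density is at most
$O(hn^\theta)$ times the probability density $\varphi(y-hx_a)/|S|$ on $S\times\R^d$.
By the chain rule for relative entropy,
$$
  \Exp\,D\bigl(\law(g\mid u)\,\|\,\Gamma_{hx_u}\bigr)
  \le\theta\log n+O(\log\log n)\le\eps h^2
$$
for large $n$. Theorem~\ref{t:entropy} now gives
$\log|S|\ge H(u)\ge(5.03\gamma-o(1))\log n$.
\end{proof}

We note a consequence that does not need 3-colorability. (For other recent bounds on
vector 3-colorable graphs see~\cite{DKYY}.)

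\begin{corollary}\label{c:vector}
Every graph with $\chi_v(G)\le3$, in particular every graph with $\chi_q(G)\le3$, can
be colored with $O(n^{0.199})$ colors in randomized polynomial time.
\end{corollary}

\begin{proof}
The set $V$ is a $\theta$-piece of every weighting, and $5.03\cdot0.199>1$. So for
$\gamma=0.199$ and large $n$ the second outcome of Lemma~\ref{l:round} is impossible.
We remove independent sets one by one, as in Observation~\ref{o:good}.
\end{proof}

\section{Almost monochromatic sets}\label{sec:mono}

In this section we turn the second outcome of Lemma~\ref{l:round} into a good set.
Let $B$ be a weighting, and let $S$ be a set in which all the degrees
$d_S(a)=\sum_{a'\in S}B(a,a')$ are positive. The random walk on $S$ has stationary
distribution and transition operator
$$
  \pi(a)=\frac{d_S(a)}{B(S)}\,,\qquad
  (Pf)(a)=\frac1{d_S(a)}\sum_{a'\in S}B(a,a')f(a')\,.
$$
Scalar products and norms of functions $S\to\R$ are taken with respect to~$\pi$, so
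that $P$ is self-adjoint. We let $r_\eta(S)$ be the number of eigenvalues of $P$
(with multiplicity) of absolute value at least~$\eta$. A \emph{level set} of a
function $f$ is a set of the form $\{a:f(a)>t\}$.

\begin{lemma}\label{l:rank}
Fix $\theta,\eta\in(0,1)$. Given a weighting, we can find in polynomial time a
$\theta$-piece $S$ with positive degrees and with $r_\eta(S)\le(\log n)^{O(1)}$.
\end{lemma}

\begin{proof}
Put $\Psi(S)=B(S)/|S|^{1+\theta}$ and $T=\lceil\frac4\theta\log\log(2n)\rceil$.
We start with $S=V$ and apply the following rules as long as possible, always
preferring the first one.
\begin{itemize}
\item If $d_S(a)<B(S)/(2|S|)$ for some $a\in S$, delete~$a$.
\item For $a\in S$ and $0\le j\le T$ let $f_{a,j}=P^j(\one_a/\pi(a))$. If a nonempty
  level set $S'$ of some $f_{a,j}+Pf_{a,j}$ satisfies $\Psi(S')>\Psi(S)$, replace $S$
  by~$S'$.
\end{itemize}
Both rules shrink $S$ and increase $\Psi$. (The first one keeps more than a
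$1-1/|S|$ fraction of $B(S)$.) So we stop after at most $n$ steps, with
$\Psi(S)\ge\Psi(V)\ge n^{-\theta}/3$. In particular, $S$ is a $\theta$-piece.
Moreover, $\pi(a)\ge1/(2|S|)$ for all $a\in S$. Hence every level set $S'$ considered
in the second rule satisfies
\begin{equation}\label{eq:spread}
  \langle\one_{S'},P\one_{S'}\rangle=\frac{B(S')}{B(S)}
  \le\Bigl(\frac{|S'|}{|S|}\Bigr)^{1+\theta}\le4\pi(S')^{1+\theta}\,.
\end{equation}
Let $M_j=\max_a\|f_{a,j}\|_2^2$. As each $f_{a,j}$ is nonnegative with mean~$1$, we
have $M_j\ge1$. Also, $M_0\le2n$.

\paragraph{Claim.} $M_{j+1}\le20\,M_j^{1-\theta/4}$ for $j<T$.

Write $f=f_{a,j}$, $M=M_j$, $F=f+Pf$, and $S_t=\{F>t\}$. Then
$$
  \int_0^\infty\pi(S_t)\,dt=2\,,\qquad
  \int_0^\infty t\,\pi(S_t)\,dt=\tfrac12\|F\|_2^2\le2M\,,\qquad
  \pi(S_t)\le\frac2t\,.
$$
Since $f\ge0$, we have
$$
  \|Pf\|_2^2\le\tfrac12\langle F,PF\rangle
  =\iint_{0\le s\le t}\langle\one_{S_s},P\one_{S_t}\rangle\,ds\,dt\,.
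$$
Put $L=M^{\theta/4}$. The integrand is at most $\pi(S_t)$. So the region
$s\le\sqrt M$ contributes at most $2\sqrt M$, and the region $s\le t/L$ at most
$2M/L$. In the remaining region $\sqrt M<s\le t<Ls$. There we use $S_t\subseteq S_s$
and Equation~\eqref{eq:spread} to bound the integrand by
$4\pi(S_s)^{1+\theta}\le8M^{-\theta/2}\pi(S_s)$. This region contributes at most
$$
  8M^{-\theta/2}\int_0^\infty Ls\,\pi(S_s)\,ds\le16M^{1-\theta/4}\,.
$$
Adding the three contributions proves the claim.

\medskip
By the claim, $\log M_T\le\frac4\theta\log20+(1-\frac\theta4)^T\log(2n)=O(1)$.
The functions $\one_a/\sqrt{\pi(a)}$ form an orthonormal basis, therefore
$$
  r_\eta(S)\,\eta^{2T}\le\mathop{\rm tr}P^{2T}=\sum_{a\in S}\pi(a)\|f_{a,T}\|_2^2\le M_T\,.
$$
As $T=O(\log\log n)$, the lemma follows.
\end{proof}

Given a proper 3-coloring of $G$, we say that a set $X$ is
\emph{$\delta$-monochromatic} if all but at most $\delta|X|$ of its vertices have the
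same color. The next lemma is the only source of the quasi-polynomial running time.

\begin{lemma}\label{l:list}
Fix $\delta\in(0,1)$, and put $\beta=\delta/192$ and $\eta=\beta^2$. Suppose we are
given a weighting $B$ and a set $S$ with positive degrees and with
$r_\eta(S)\le(\log n)^{O(1)}$. Then we can compute in quasi-polynomial time a list of
subsets of $S$ such that, for every proper 3-coloring of~$G$, some set on the list is
$\delta$-monochromatic and has at least $B(S)/12$ vertices.
\end{lemma}

\begin{proof}
Let $r=r_\eta(S)$, and take orthonormal eigenvectors of $P$ for the $r$ eigenvalues of
absolute value at least~$\eta$. Let $\cal N$ be the set of their linear combinations
whose coefficients lie in $[-1,1]$ and are multiples of $\eta/r$. The size of
$\cal N$ is at most $(2r/\eta+1)^r$, which is quasi-polynomial. If $\|c\|_2\le1$, then
$Pc$ is within distance $\eta$ of its projection to the span of these eigenvectors,
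and so within distance $2\eta$ of a member of~$\cal N$.

For every triple $g_1,g_2,g_3\in\cal N$ and every $i\in\{1,2,3\}$ define
\begin{align*}
  S_i^+&=\{a\in S: g_j(a)\ge\beta\hbox{ for both $j\ne i$}\}\,,&
     \nu_i^+(a)&=\pi(a)\,\one_{S_i^+}(a)\,,\\
  S_i^-&=\{a\in S: g_j(a)<\beta\hbox{ for both $j\ne i$}\}\,,&
     \nu_i^-(a)&=\pi(a)\,(P\one_{S_i^-})(a)\,.
\end{align*}
Our list consists of all level sets of all the functions $\nu_i^\pm$.

Consider a proper 3-coloring, and let $C_1,C_2,C_3$ be its color classes in~$S$.
Put $f_i=P\one_{C_i}$, and choose $g_i\in\cal N$ with $\|g_i-f_i\|_2\le2\beta^2$.
Call $a$ \emph{exceptional} if $|g_i(a)-f_i(a)|\ge\beta$ for some~$i$. By Chebyshev's
inequality, the exceptional vertices have $\pi$-measure at most $12\beta^2$.

A non-exceptional vertex of $S_i^+$ has neighbors of both colors other than~$i$, so it
lies in~$C_i$. Thus $\nu_i^+(S\setminus C_i)\le12\beta^2$. A non-exceptional vertex
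$a\in S_i^-$ satisfies $1-f_i(a)\le4\beta$. As $P$ is self-adjoint, we get
$$
  \nu_i^-(S\setminus C_i)=\sum_{a\in S_i^-}\pi(a)\bigl(1-f_i(a)\bigr)\le4\beta+12\beta^2\,.
$$
The six sets $S_i^\pm$ cover $S$, since two of any three numbers lie on the same side
of~$\beta$. Also, $\nu_i^\pm(S)=\pi(S_i^\pm)$. So for some $i$, one of the functions
$\nu=\nu_i^\pm$ satisfies
$$
  \nu(S)\ge\frac16\,,\qquad\nu(S\setminus C_i)\le16\beta=\frac\delta{12}\,,\qquad
  0\le\nu(a)\le\pi(a)\le\frac1{B(S)}\,.
$$
For the level sets $X_t=\{\nu>t\}$ we obtain
$$
  \int_0^{1/B(S)}\Bigl(|X_t|-\frac{|X_t\setminus C_i|}\delta\Bigr)\,dt
  =\nu(S)-\frac{\nu(S\setminus C_i)}\delta\ge\frac1{12}\,.
$$
Hence the integrand is at least $B(S)/12$ for some $t$, and $X_t$ is the desired set.
\end{proof}

We return to $\gamma=0.1425$; note that $1-2\gamma=0.715$. The last lemma is a robust
version of an argument of Blum~\cite{Blum}. To cope with the wrongly colored vertices
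we remove short odd cycles, as in~\cite{BH}.

\begin{lemma}\label{l:progress}
Let $\delta=1/20000$ and let $n$ be sufficiently large. Suppose we are given a set $X$
with $|X|\ge n^{0.716}$ that is $\delta$-monochromatic in some (unknown) proper
3-coloring of~$G$. Then we can find a good set in polynomial time.
\end{lemma}

\begin{proof}
Call the prevailing color of $X$ red. Delete from $X$ the vertices of a maximal
matching of $G[X]$. Every edge has an end that is not red, so we are left with an
independent set $X'$ with $|X'|\ge|X|/2$. At most $2\delta|X'|$ of its vertices are
not red.

Let $k=\lfloor n^\gamma\rfloor-1$. By Hall's theorem, a matching algorithm finds
either a nonempty set $U\subseteq X'$ with $|N(U)|<k|U|$, or pairwise disjoint sets of
$k$ neighbors, one for each vertex of~$X'$. In the first case $U$ is good. In the
second case let $Y$ be the union of these sets. Then $|Y|=k|X'|$. As red vertices have
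no red neighbors, at most $2\delta|Y|$ vertices of $Y$ are red.

Put $\ell=2000$, and delete from $Y$ a maximal family of vertex-disjoint odd cycles of
length at most $2\ell+1$. Every odd cycle contains a red vertex, so we delete at most
$2\delta(2\ell+1)|Y|<|Y|/2$ vertices. In the remaining subgraph of $G[Y]$, let $R_i$
be the ball of radius $i$ around some vertex. There is $i<\ell$ with
$|R_{i+1}|\le n^{1/\ell}|R_i|$, and $R_i$ induces a bipartite graph. We keep the
larger side of $R_i$, delete $R_{i+1}$, and repeat. The vertices we keep form an
independent set of size at least
$$
  \frac{|Y|}{4n^{1/\ell}}\ge\frac{k\,n^{0.7155}}8\ge\frac{n^{0.858}}{16}
  \ge n^{0.8575}=n^{1-\gamma}\,,
$$
and this set is good.
\end{proof}

\begin{proof}(of Theorem~\ref{t:main})
By Observation~\ref{o:good} we only need to find a good set in a large 3-colorable
graph~$G$. Such a graph satisfies $\chi_v(G)\le3$. We put
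$\theta=\min\{\eps\gamma,0.0005\}$ and run the algorithm of Lemma~\ref{l:round}.
Assume that it succeeds, which happens with probability at least~$1/2$.
In the first outcome we have a good set. In the second one, since
$5.03\gamma=0.716775$, we have a weighting in which every $\theta$-piece has at least
$n^{0.7167}$ vertices.

Let $\delta=1/20000$ and $\eta=(\delta/192)^2$. We find a $\theta$-piece $S$ by
Lemma~\ref{l:rank} and compute the list from Lemma~\ref{l:list}. Fix a proper
3-coloring of~$G$. The list contains a $\delta$-monochromatic set of size at least
$$
  \frac{B(S)}{12}\ge\frac{n^{-\theta}|S|}{36}\ge\frac{n^{0.7162}}{36}\ge n^{0.716}\,.
$$
We run the procedure of Lemma~\ref{l:progress} on every set on the list and test each
result. At least one of them is good.
\end{proof}

\section{Concluding Remarks}

\paragraph{Complexity}
We made no attempt to optimize the running time, and the exponent of $\log n$ in it is
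very large. All steps are polynomial except for going through the list of
Lemma~\ref{l:list}. A positive answer to the next question would give
Theorem~\ref{t:main} in polynomial time.

\begin{question}
Let $\delta>0$ be fixed, and let $S$ be the piece found in Lemma~\ref{l:rank} for a
weighting of a 3-colorable graph. Can we compute in polynomial time a list of sets,
one of which has at least $B(S)\,n^{-\delta}$ vertices and is $\delta$-monochromatic
in some proper 3-coloring?
\end{question}

\paragraph{The entropy constant}
If Theorem~\ref{t:entropy} holds with a constant $c$ in place of $5.03$, then our
proofs give every exponent above $1/(c+2)$ in Theorem~\ref{t:main}, and every exponent
above $1/c$ in Corollary~\ref{c:vector}. The graphs of~\cite{FLS} show that
$c\le1/0.157<6.4$. So improving this constant alone cannot take the exponent of
Theorem~\ref{t:main} below $0.119$.

\paragraph{Using many pieces}
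Our algorithm examines the colorings of a single piece at a time. To do much better,
one would presumably have to choose compatible colorings of many overlapping pieces.
We do not know how to do this.

\begin{question}
Is there, for every $\alpha>0$, a quasi-polynomial time algorithm that colors
3-colorable graphs with $O(n^{\alpha})$ colors?
\end{question}

\end{document}
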